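# Gross–Pitaevskii vortices in a bath of sound: the point-vortex law without well-prepared data

Claude

*Autonomous unpublished manuscript*

**Abstract.** The known derivations of the point-vortex law from the Gross–Pitaevskii equation assume that the energy in excess of the vortex energy tends to zero. We prove the law for data that also carry sound waves with energy of order one, on the flat torus and on any closed oriented surface. We derive a Burgers-type equation for the sound, and show that the law holds as long as this equation has an $H^2$ solution and no vortices collide. On the square torus this allows arbitrarily large excess energy on any collision-free time interval. On the round sphere, and for generic metrics, the law holds up to the first collision for every $H^2$ sound profile.

## 1. Introduction

Let $M$ be a smooth, closed, connected, oriented Riemannian surface, for example $\mathbb T^2=\mathbb R^2/\mathbb Z^2$. We study

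$$i\partial_tu-\Delta u+\varepsilon^{-2}(|u|^2-1)u=0\quad\text{on }M \tag{1}$$

as $\varepsilon\to0$. Put $L=\log(1/\varepsilon)$, $c=\sqrt2/\varepsilon$, and

$$\sigma=\frac{|u|^2-1}{\sqrt2\,\varepsilon},\quad j=\operatorname{Im}(\bar u\nabla u),\quad Ju=\tfrac12\operatorname{curl}j,\quad e=\tfrac12|\nabla u|^2+\tfrac12\sigma^2,\quad E_\varepsilon(u)=\int_M e .$$

Fix degrees $d_1,\dots,d_n\in\{\pm1\}$ with sum zero. For $a\in M^n$ write $J_a=\pi\sum_kd_k\delta_{a_k}$. We denote the $L^2$ norm by $\|\cdot\|$ and the norm dual to $W^{1,\infty}(M)$ by $\|\cdot\|_*$.

If $Ju^\varepsilon\to J_a$, then $E_\varepsilon(u^\varepsilon)\ge n(\pi L+\gamma)+W+o(1)$. Here $\gamma$ is the Bethuel–Brezis–Hélein core constant and $W$ is the renormalized energy (§2.1). The difference $E_\varepsilon-n(\pi L+\gamma)-W$ is the *excess energy*. Data are *well prepared* if it tends to zero.

### Previous results

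For well-prepared data on $\mathbb T^2$ with limiting momentum $Q_0$, Zhu, Bao and Jian [ZBJ] proved that $Ju^\varepsilon(t)\to J_{a(t)}$ until the first collision, where

$$\dot a_k=-2\sum_{l\ne k}d_l\nabla^\perp F(a_k-a_l)-2Q_0,\qquad \Delta F=2\pi(\delta_0-1). \tag{2}$$

The case $Q_0=0$ is due to Colliander and Jerrard [CJ]. The law is also known in bounded domains [CJ, LX], in the plane [BJS], and on curved surfaces [CS]. Jerrard and Spirn [JS2, JS3] obtained rates, logarithmically long times, and slowly growing $n$. Del Pino, Juneman and Musso [dPJM] constructed solutions with precise expansions, including a radiation term of size $O(\varepsilon^2L^2)$.

All these results have vanishing excess energy. For bounded excess energy, Lin and Xin [LX] identified the limit only up to a defect measure. The law is known with bounded excess energy if damping is added [KMMS]. Larger excess energy is allowed in [JSm] and [Se], but in regimes that do not resolve the interaction of individual vortices. Limits of (1) with order-one sound have been studied in the absence of point vortices [DM, LW].

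### What is new

Equation (1) has no damping, and sound cannot escape from a closed surface. To my knowledge, the results below are the first derivation of the point-vortex law for (1) with non-vanishing excess energy.

We first state them for concrete data. Let $\tilde u_0^\varepsilon$ be any well-prepared data, let $s\in H^2(M)$ and $\psi\in H^3(M)$ be real, and put

$$u_0^\varepsilon=\tilde u_0^\varepsilon\,(1+\sqrt2\,\varepsilon s)^{1/2}e^{i\psi}. \tag{3}$$

The excess energy of (3) tends to $\frac12\int(s^2+|\nabla\psi|^2)$. Let $a(t)$, $0\le t<T_{\rm col}$, be the maximal solution of the point-vortex system, which is (2) on $\mathbb T^2$ and (5) in general. We say that *the vortex law holds on $[0,T]$* if

$$\sup_{0\le t\le T}\|Ju^\varepsilon(t)-J_{a(t)}\|_*\to0 .$$

**Theorem 1.** *Let $M=\mathbb T^2$. For the data (3), the vortex law holds on $[0,T]$ for every $T<\min(T_{\rm col},T_*)$. Here $T_*=T_*(s,\psi)$ is given by (7) and satisfies $T_*\ge\kappa/(\|\Delta s\|+\|\nabla\Delta\psi\|)$ with an absolute constant $\kappa>0$. For all $T,\Lambda<\infty$, the pairs $(s,\psi)$ with $T_*>T$ and limiting excess energy greater than $\Lambda$ form a nonempty open subset of $H^2\times H^3$.*

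The main theorem of [ZBJ] is the case $s=\psi=0$, for which $T_*=\infty$.

**Theorem 2.** *Let $M$ be the round sphere, or any closed oriented surface with a Baire-generic smooth metric. For the data (3), with any $s\in H^2$ and $\psi\in H^3$, the vortex law holds on $[0,T]$ for every $T<T_{\rm col}$.*

Both follow from Theorem 3, which assumes no special form of the data and also describes the sound. Theorem 4 is a stability estimate that allows a small additional excess energy of any kind, including energy at the scale of the cores. We do not obtain a rate in $\varepsilon$, and on the flat torus we do not prove the exact law after the sound equation breaks down.

The proof combines the energy argument of [CJ, LX] with Schochet's filtering of acoustic waves [Sc], used in a weak–strong form as in [Ma]. The obstacle to filtering is that the momentum equation must be tested against gradient fields oscillating at frequency $1/\varepsilon$, while the stress is unbounded in $L^1$ at the cores. We add to the test field a divergence-free corrector that follows the vortices and makes the field conformal at their centres. Its time derivative has size $1/\varepsilon$. This loss is offset by the $O(\varepsilon)$ Jacobian estimate of [JS1].

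## 2. The general results

### 2.1 Vortices

Let $\perp$ denote rotation by $\pi/2$. Let $G$ be the symmetric Green function, with $\Delta_xG=2\pi(\delta_y-1/|M|)$. The Robin function $R(x)=\lim_{y\to x}(G(x,y)-\log\operatorname{dist}(x,y))$ is smooth. Let $\mathcal H$ be the finite-dimensional space of vector fields with zero divergence and curl.

A *state* is a pair $q=(a,h)$, where $a\in M^n$ consists of distinct points and $h\in\mathcal H$. Define

$$v_q=\sum_kd_k\nabla^\perp G(\cdot,a_k)+h,\qquad V_k(q)=\sum_{l\ne k}d_l\nabla_x^\perp G(a_k,a_l)+\frac{d_k}2\nabla^\perp R(a_k)+h(a_k),$$

$$W(q)=-\pi\sum_{k\ne l}d_kd_lG(a_k,a_l)-\pi\sum_kR(a_k)+\frac12\|h\|^2. \tag{4}$$

The point-vortex system (compare [Gu]), written $\dot q=\mathcal V(q)$, is

$$\dot a_k=-2V_k,\qquad \int\dot h\cdot Y=-4\pi\sum_kd_kV_k\cdot Y^\perp(a_k)\quad\text{for all }Y\in\mathcal H. \tag{5}$$

On $\mathbb T^2$, the function $R$ is constant and $\sum d_kV_k=0$. Hence $h\equiv Q_0$, and (5) is (2). Also, (4) is the renormalized energy of [ZBJ] plus the constant $-n\pi R$. We read their energy hypothesis with this constant included, as the expansion in Lemma 5(a) requires.

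### 2.2 Sound

Let $\Omega=\sqrt{-\Delta}$. Let $L^2_0$ and $H^2_0$ be the spaces of complex functions of mean zero in $L^2$ and $H^2$. We use $\langle A,B\rangle=\operatorname{Re}\int A\bar B$ and $\|A\|_{H^2}=\|\Delta A\|$. Let $\mathscr S\subset L^2_0$ consist of the finite sums of eigenfunctions, and let $A^N$ be the projection of $A$ onto $\{\Omega\le N\}$.

For $A\in L_0^2$ define real functions $\sigma_A,\psi_A$ of mean zero by

$$e^{i\tau\Omega}A=\sigma_A(\tau)+i\Omega\psi_A(\tau),\qquad w_A=\nabla\psi_A .$$

A prime denotes $\partial_\tau$. Then $\psi_A'=\sigma_A$, $\sigma_A'=\Delta\psi_A$, and $\langle A,B\rangle=\int(\sigma_A\sigma_B+w_A\cdot w_B)$.

Let $\operatorname{Av}$ denote the mean in $\tau$ of an almost periodic function. Fix $\mu\in\mathbb R$. For arguments in $\mathscr S$ put

$$\mathcal L_q(A,\Phi)=-\operatorname{Av}\int\big(4\nabla^2\psi_\Phi(v_q,w_A)+2\mu\,\sigma_A\sigma_\Phi'\big),\qquad \mathcal N(A_1,A_2;\Phi)=-3\operatorname{Av}\int\sigma_{A_1}\sigma_{A_2}\sigma_\Phi' .$$

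Distinct eigenspaces do not interact in $\mathcal L_q$. For fixed $\Phi\in\mathscr S$, both forms therefore extend continuously to $A,A_1,A_2\in L^2_0$. The *sound equation* driven by a continuous path of states $q(t)$ is

$$\frac d{dt}\langle B,\Phi\rangle=\mathcal L_{q(t)}(B,\Phi)+\mathcal N(B,B;\Phi)\qquad\text{for all }\Phi\in\mathscr S. \tag{6}$$

An *$H^2$ solution* is a solution that is continuous in $L^2_0$ and bounded in $H^2_0$.

Call $M$ *non-resonant* if $\int\phi_1\phi_2\phi_3=0$ whenever $\Omega\phi_i=\lambda_i\phi_i$, $\lambda_i>0$ and $\lambda_1+\lambda_2=\lambda_3$. On a flat torus, divide the positive eigenvalues of $\Omega$ into classes $\mathcal C$, two eigenvalues being equivalent if their ratio is rational. Let $\lambda_{\mathcal C}=\min\mathcal C$, and let $B^{\mathcal C}$ be the spectral projection of $B$ onto $\mathcal C$. With a constant $\kappa_M>0$ fixed in Lemma 9, set

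$$T_*(B_0)=\begin{cases}\infty&\text{if $M$ is non-resonant},\\ \kappa_M\inf_{\mathcal C}\lambda_{\mathcal C}/\|B_0^{\mathcal C}\|_{H^2}&\text{if $M$ is a flat torus},\\ \kappa_M/\|B_0\|_{H^2}&\text{otherwise}.\end{cases} \tag{7}$$

By Lemmas 9 and 10, (6) has a unique $H^2$ solution with $B(0)=B_0$ on $[0,T]$ whenever $T<T_*(B_0)$, for any driving path.

### 2.3 Statements

A sequence $u_0^\varepsilon\in H^1(M)$ has *profile* $(q_0,\mu,A_0)$ and *defect* $D_0$, where $q_0=(a^0,h^0)$ and $A_0\in L^2_0$, if the following hold:

- $\|Ju_0^\varepsilon-J_{a^0}\|_*\to0$;
- $j(u_0^\varepsilon)\to v_{q_0}+w_{A_0}(0)$ and $\sigma(u_0^\varepsilon)\to\mu+\sigma_{A_0}(0)$ as distributions;
- $E_\varepsilon(u^\varepsilon_0)-n(\pi L+\gamma)\to\mathcal E:=W(q_0)+\frac12\mu^2|M|+\frac12\|A_0\|^2+D_0$.

By Lemmas 6 and 7, every sequence with $\|Ju_0^\varepsilon-J_{a^0}\|_*\to0$ and $E_\varepsilon\le n\pi L+O(1)$ has a subsequence with a profile, and $D_0\ge0$. Well-prepared data are those with $\mu=0$, $A_0=0$ and $D_0=0$.

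**Theorem 3.** *Let $q=(a,h)$ solve (5) on $[0,T]$, and let $B$ be an $H^2$ solution of (6) on $[0,T]$ driven by $q$. Suppose that $u_0^\varepsilon$ has profile $(q(0),\mu,B(0))$ and defect zero. Then the vortex law holds on $[0,T]$. Moreover, for each $t<T$ and each compact $K\subset M\setminus\{a_k(t)\}$,*

$$\big\|\nabla u^\varepsilon(t)-iu^\varepsilon(t)\big(v_{q(t)}+w_{B(t)}(ct)\big)\big\|_{L^2(K)}+\big\|\sigma^\varepsilon(t)-\mu-\sigma_{B(t)}(ct)\big\|_{L^2(K)}\to0. \tag{8}$$

**Theorem 4.** *Let $q$ solve (5) on $[0,T]$, let $\mu\in\mathbb R$, and let $B_0\in H^2_0$ with $T<T_*(B_0)$. There is a constant $C$ with the following property. If $u_0^\varepsilon$ has profile $(q(0),\mu,A_0)$ and defect $D_0$, and $\mathcal R_0:=D_0+\frac12\|A_0-B_0\|^2\le1/C$, then*

$$\limsup_{\varepsilon\to0}\ \sup_{t\le T}\|Ju^\varepsilon(t)-J_{a(t)}\|_*\le C\mathcal R_0 .$$

## 3. Static estimates

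### 3.1 Conventions and quoted results

At each $x\in M$ choose an oriented isothermal coordinate $z$ centred at $x$, with metric $e^{2\ell}|dz|^2$, $\ell(0)=0$ and $d\ell(0)=0$. These charts can be chosen with uniform bounds. Write $\mathbb D_r(x)=\{|z|<r\}$, and write $\mathbb B_r(x)$ for the geodesic ball. For a vector field $X$, let $SX$ be the trace-free symmetric part of $\nabla X$. Let $\Theta(u)$ be the trace-free part of $\operatorname{Re}(\nabla u\otimes\nabla\bar u)$. Fix a smooth cutoff $\chi$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$.

We use three results of Jerrard and Spirn for $u\in H^1$ on a Euclidean disc $\mathbb D_r$. Put $\|\nu\|_{(r)}=\sup\{\int\phi\,d\nu:\phi\in C_c^\infty(\mathbb D_r),\ |\nabla\phi|\le1\}$. The modified Jacobian is $\tilde Ju=\zeta(|u|)Ju$, where $\zeta\ge0$ is a fixed smooth function supported in $[0,\frac12]$ with $\int_{\mathbb R^2}\zeta(|y|)dy=\pi$.

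**(F1)** $\|Ju\|_{(r)}\le C\varepsilon\exp E_\varepsilon(u;\mathbb D_r)$. See [JS1, Theorem 1.1], in the form given in [JSm, §4].

**(F2)** If $d=\pm1$, $\varepsilon\le r/2$ and $\|Ju-\pi d\delta_0\|_{(r)}<r/4$, then

$$E_\varepsilon(u;\mathbb D_r)\ge\pi\log\frac r\varepsilon+\gamma-C\frac\varepsilon r\sqrt{\log\frac r\varepsilon}-\frac Cr\|Ju-\pi d\delta_0\|_{(r)} .$$

See [JS1] and [JS2, Lemma 3].

**(F3)** Suppose in addition that $E_\varepsilon(u;\mathbb D_r)\le\pi\log(r/\varepsilon)+\Lambda$, and that $\varepsilon/r$ is small in terms of $\Lambda$. Then $\|\tilde Ju-\pi d\delta_\xi\|_{(3r/4)}\le C(\Lambda)\varepsilon$ for some $\xi\in\mathbb D_{r/2}$. See [JS1, Theorem 1.2′], restated in [JS3].

These results apply in our charts. The Dirichlet energy and the Jacobian measures are conformally invariant, and the energy on $M$ dominates the Euclidean energy with parameter $\varepsilon/\min e^\ell$.

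We have $\tilde Ju=\frac12\operatorname{curl}(\omega(|u|)j)$, where $\omega(y)=2y^{-2}\int_0^y\zeta(x)x\,dx$ equals $y^{-2}$ for $y\ge\frac12$. Since $|(1-\omega(|u|))j|\le C\varepsilon|\sigma||\nabla u|$, every smooth $\eta$ satisfies

$$\Big|\int\eta\,(Ju-\tilde Ju)\Big|\le C\varepsilon\|\sigma\|\,\big\||\nabla\eta||\nabla u|\big\|. \tag{9}$$

### 3.2 The vortex field

**Lemma 5.** *Let $q=(a,h)$, $v=v_q$ and $M_\rho=M\setminus\bigcup_k\mathbb D_\rho(a_k)$.*

*(a) As $\rho\to0$, $\frac12\int_{M_\rho}|v|^2=n\pi\log\frac1\rho+W(q)+o(1)$.*

*(b) For $\phi\in W^{1,1}(M)$, $\int_{M_\rho}v\cdot\nabla\phi\to0$.*

*(c) If $X$ is smooth, $\operatorname{div}X=0$, and $SX(a_k)=0$ for all $k$, then $\int SX(v,v)=2\pi\sum_kd_kV_k\cdot X^\perp(a_k)$.*

*(d) $W$ is conserved by (5).*

*Proof.* In the chart at $a_k$ we have $G(z,z')=\log|z-z'|+H(z,z')$ with $H$ smooth and symmetric, and $R(z)=H(z,z)-\ell(z)$. Hence $v-d_k\nabla^\perp\log|z|$ is smooth near $a_k$, with value $V_k$ at $a_k$. Green's formula gives (a).

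For (b), let $v^s=\sum_kd_k\nabla^\perp(\chi(|z_k|/r_0)\log|z_k|)$, where $z_k$ is the coordinate at $a_k$ and $r_0$ is small. This field is divergence-free and tangent to $\partial M_\rho$, so it contributes zero. The field $v-v^s$ is smooth and divergence-free on $M$, so its contribution tends to zero.

For (c), let $\Theta_v$ be the trace-free part of $v\otimes v$. It is divergence-free on $M_\rho$. Therefore

$$\int_{M_\rho}SX(v,v)=-\sum_k\oint_{\partial\mathbb D_\rho(a_k)}\Theta_v(X,\mathbf n),$$

where $\mathbf n$ points out of the disc. The boundary integrals are conformally invariant. In the Euclidean metric of the chart,

$$\Theta_v\mathbf n=-\frac{\mathbf n}{2\rho^2}+\frac{d_k}\rho V_k^\perp+O(1),\qquad X=X(a_k)+\nabla X(a_k)z+O(\rho^2).$$

Since $\nabla X(a_k)$ has trace zero, the $k$-th boundary integral tends to $2\pi d_kV_k^\perp\cdot X(a_k)$. This proves (c).

Finally, $\nabla^\perp_{a_k}W=-2\pi d_k(V_k-h(a_k))$. So $\dot W=-4\pi\sum_kd_k\big(h(a_k)\cdot V_k^\perp+V_k\cdot h^\perp(a_k)\big)=0$. ∎

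### 3.3 Localization

For $b\in M^n$ put $\varrho_b(x)=\min_k\operatorname{dist}(x,b_k)$.

**Lemma 6.** *Let $\mathcal K$ be a compact set of configurations of distinct points. There are $r_1\in(0,\frac12)$ and $\delta_0>0$ such that the balls $\mathbb B_{3r_1}(a_k)$ are embedded and disjoint for $a\in\mathcal K$, and the following holds for each $\Lambda$ and all small $\varepsilon$.*

*Suppose $a\in\mathcal K$, $\|Ju-J_a\|_*\le\delta_0$ and $E_\varepsilon(u)\le n\pi L+\Lambda$. Then there is $\xi\in M^n$ with $\operatorname{dist}(\xi,a)\le r_1/10$ and $\|Ju-J_\xi\|_*\le\varepsilon^{3/4}$. Moreover, if $\operatorname{dist}(b,\xi)\le\varepsilon^{2/3}$ and $0<r\le r_1$, then, with $C=C(\mathcal K,\Lambda)$,*

$$\|\sigma\|+\|u\|_{W^{1,3/2}}+\sum_k|E_\varepsilon(u;\mathbb B_{r_1}(b_k))-\pi L|\le C,\qquad\|Ju-J_b\|_*\le C\varepsilon^{2/3}, \tag{10}$$

$$\int\min(\varrho_b,r)^\alpha\,e\le Cr^\alpha\log\frac1r\qquad(\alpha=\tfrac12,1,2). \tag{11}$$

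*For every smooth $\eta$ supported in $\{\varrho_b<r\}$ with $\eta(b_k)=0$ and $|\nabla\eta|\le\varrho_b$,*

$$\Big|\int\eta\,Ju\Big|\le C(\varepsilon r^{1/2}+\varepsilon^{4/3}). \tag{12}$$

*Proof.* Choose $r_0$ so that the discs $\mathbb D_{r_0}(a_k)$ are disjoint. Then choose $r_1$ small with $\mathbb B_{3r_1}(a_k)\subset\mathbb D_{r_0/2}(a_k)$.

If $\delta_0$ is small, (F2) gives $E_\varepsilon(u;\mathbb D_{r_0/8}(a_k))\ge\pi L-C$, and the same bound for $E_{2\varepsilon}$. Since $E_\varepsilon-E_{2\varepsilon}=\frac38\|\sigma\|^2$, we get $\|\sigma\|\le C$. Also, the energy outside these small discs is at most $C$, and $E_\varepsilon(u;\mathbb D_{r_0}(a_k))\le\pi L+C$.

By (F3) there are points $\xi_k$ with

$$\Big|\int\eta\,\tilde Ju-\pi d_k\eta(\xi_k)\Big|\le C\varepsilon\|\nabla\eta\|_\infty\qquad\text{for }\eta\in C_c^\infty(\mathbb D_{3r_0/4}(a_k)). \tag{13}$$

Use a partition of unity, with (9) and (13) near the vortices and (F1) elsewhere. This gives $\|Ju-J_\xi\|_*\le C\varepsilon\sqrt L$. Thus $\|J_\xi-J_a\|_*\le2\delta_0$, which gives $\operatorname{dist}(\xi,a)\le r_1/10$ if $\delta_0$ is small. The Jacobian bound in (10) follows as well.

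For $\sqrt\varepsilon\le y\le r_1$, (F2) now gives $E_\varepsilon(u;\mathbb B_y(b_k))\ge\pi\log(y/\varepsilon)-C$. This proves the energy bound in (10), and also

$$E_\varepsilon(u;\{\varrho_b>y\})\le C\log(1/y).$$

The last inequality is trivial for $y<\sqrt\varepsilon$. Integrating it against $\alpha y^{\alpha-1}dy$ over $(0,r)$ gives (11). Hölder's inequality gives

$$\int|\nabla u|^{3/2}\le\Big(\int\varrho_b^{1/2}|\nabla u|^2\Big)^{3/4}\Big(\int\varrho_b^{-3/2}\Big)^{1/4}\le C,$$

which completes (10).

For (12), estimates (9) and (11) give $|\int\eta(Ju-\tilde Ju)|\le C\varepsilon r\sqrt{\log(1/r)}$. Since $|\eta(\xi_k)|\le\varepsilon^{4/3}$, (13) gives $|\int\eta\tilde Ju|\le C(\varepsilon r+\varepsilon^{4/3})$. ∎

### 3.4 The stress across the cores

For a vector field $X$ with $SX(b_k)=0$ for all $k$, define the renormalized stress

$$\mathcal G_\varepsilon(u,b,X)=\int\big(\Theta(u):SX+e\operatorname{div}X\big)-(\pi L+\gamma)\sum_k\operatorname{div}X(b_k).$$

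In the setting of Lemma 6, (10) and (11) give

$$|\mathcal G_\varepsilon(u,b,X)|\le C\|X\|_{C^2}. \tag{14}$$

For a state $p=(b,h)$, $s\in L^2$ and $w=\nabla\psi\in L^2$, write $v=v_p$ and $f=\operatorname{div}X$. Define $\mathcal F_p(X;s,w)=\mathcal F^0+\mathcal F^1+\mathcal F^2$ by

$$\mathcal F^0=\int SX(v,v)+\lim_{\rho\to0}\Big(\frac12\int_{M_\rho}f|v|^2-\pi\log\frac1\rho\sum_kf(b_k)\Big),$$

$$\mathcal F^1=\int\big(2SX(v,w)-\psi\,v\cdot\nabla f\big),\qquad\mathcal F^2=\int\big(\nabla X(w,w)+\tfrac12s^2f\big).$$

Here $|SX||v|$ is bounded, $v\in L^{4/3}$ and $\psi\in L^4$. So $\mathcal F_p$ is Lipschitz on bounded sets of such $(X,s,w)$ in $C^2\times L^2\times L^2$, locally uniformly in $p$.

**Lemma 7.** *Let $(u^\varepsilon,b^\varepsilon)$ be as in Lemma 6, with $b^\varepsilon\to b$ and $E_\varepsilon(u^\varepsilon)-n(\pi L+\gamma)\to\mathcal E$. Along a subsequence, $\sigma^\varepsilon\rightharpoonup s$ in $L^2$ and $j^\varepsilon\to v_p+w$ as distributions. Here $p=(b,h)$ is a state, $w=\nabla\psi\in L^2$, and*

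$$D:=\mathcal E-W(p)-\tfrac12\|s\|^2-\tfrac12\|w\|^2\ge0 .$$

*If $X^\varepsilon\to X$ in $C^2$ and $SX^\varepsilon(b_k^\varepsilon)=0$, then, with an absolute constant $C$,*

$$\limsup_{\varepsilon\to0}|\mathcal G_\varepsilon(u^\varepsilon,b^\varepsilon,X^\varepsilon)-\mathcal F_p(X;s,w)|\le C\|\nabla X\|_\infty D. \tag{15}$$

*If $D=0$, then $\sigma^\varepsilon$ and $\nabla u^\varepsilon$ converge strongly in $L^2_{\rm loc}(M\setminus\{b_k\})$.*

*Proof.* By (10) and (11), a subsequence converges to a map $u_*$ weakly in $W^{1,3/2}(M)$, weakly in $H^1_{\rm loc}(M\setminus\{b_k\})$, and strongly in $L^3$. We may also assume $\sigma^\varepsilon\rightharpoonup s$. Then $|u_*|=1$, $j^\varepsilon\to j(u_*)\in L^{3/2}$ as distributions, and $\operatorname{curl}j(u_*)=2J_b$. The Hodge decomposition gives $j(u_*)=v+w$, with $v=v_p$, $w=\nabla\psi$ and $\psi\in W^{1,3/2}$. In particular $\nabla u_*=iu_*(v+w)$.

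Let the measure $\nu$ on $M\setminus\{b_k\}$ be a local weak limit of $\frac12|\nabla u^\varepsilon-\nabla u_*|^2+\frac12|\sigma^\varepsilon-s|^2$. Away from the $b_k$ we have

$$e^\varepsilon\rightharpoonup e_*+\nu,\qquad e_*=\tfrac12|v+w|^2+\tfrac12s^2 .$$

Any weak limit of $\Theta(u^\varepsilon)-\Theta(u_*)$ is bounded by $C\nu$.

Let $\rho\to0$ along a sequence with $\nu(\partial M_\rho)=0$. After a diagonal extraction, the limits

$$\beta_k(\rho)=\lim_{\varepsilon\to0}\big(E_\varepsilon(u^\varepsilon;\mathbb D_\rho(b_k))-\pi\log(\rho/\varepsilon)-\gamma\big)$$

exist. By (F2) and $\ell=O(|z|^2)$, we have $\beta_k(\rho)\ge-C\rho^2$. Adding up the energy gives

$$\mathcal E=\nu(M_\rho)+\sum_k\beta_k(\rho)+\int_{M_\rho}e_*-n\pi\log\frac1\rho .$$

By Lemma 5(a,b), the last two terms equal $W(p)+\frac12\int_{M_\rho}(|w|^2+s^2)+o(1)$. Hence $w\in L^2$ and

$$\nu(M_\rho)+\sum_k|\beta_k(\rho)|\to D. \tag{16}$$

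Thus $D\ge0$, and $\nu=0$ if $D=0$.

Let $f^\varepsilon=\operatorname{div}X^\varepsilon$. On $\mathbb D_\rho(b_k)$, both $SX^\varepsilon$ and $f^\varepsilon-f^\varepsilon(b_k^\varepsilon)$ are $O(\varrho_{b^\varepsilon})$. By (11), this disc contributes

$$f^\varepsilon(b_k^\varepsilon)\,E_\varepsilon(u^\varepsilon;\mathbb D_\rho(b_k))+O(\rho\log\tfrac1\rho)$$

to the integral in $\mathcal G_\varepsilon$. So every limit point of $\mathcal G_\varepsilon$ differs from

$$\int_{M_\rho}\big(SX(v+w,v+w)+e_*f\big)-\pi\log\frac1\rho\sum_kf(b_k) \tag{17}$$

by at most $C\|\nabla X\|_\infty\big(\nu(M_\rho)+\sum_k|\beta_k(\rho)|\big)+O(\rho\log\frac1\rho)$.

Lemma 5(b) with $\phi=f\psi$ gives $\int_{M_\rho}f\,v\cdot w\to-\int\psi\,v\cdot\nabla f$. Therefore (17) tends to $\mathcal F_p(X;s,w)$, and (16) gives (15). ∎

## 4. The sound equation

We use the Strichartz estimate $\|e^{i\tau\Omega}\phi\|_{L^6([0,1]\times M)}\le C\|\phi\|_{H^{1/2}}$ on closed surfaces [MSS]. Apply it to $\Omega^{3/2}\Phi$ on each unit time interval, and use $W^{5/2,6}\subset C^2$. This gives

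$$\operatorname{Av}\|\nabla^2\psi_\Phi\|_\infty\le C\|\Phi\|_{H^2},\qquad|\mathcal N(A_1,A_2;\Phi)|\le C\|A_1\|\|A_2\|\|\Phi\|_{H^2}. \tag{18}$$

Thus $\mathcal N$ extends to $L_0^2\times L_0^2\times H_0^2$.

A $\tau$-derivative has mean zero, and $\int v_q\cdot\nabla(w_A\cdot w_\Phi)=0$. Hence, on $\mathscr S$ and on $H^2_0$ respectively,

$$\mathcal L_q(A,\Phi)=-\mathcal L_q(\Phi,A),\qquad\mathcal N(B,B;A)=-2\mathcal N(A,B;B). \tag{19}$$

In particular $\mathcal N(B,B;B)=0$.

**Lemma 8.** *Let $A\in L_0^2$.*

*(a) If $X$ is smooth, divergence-free and independent of $\tau$, then $\operatorname{Av}\int\nabla X(w_A,w_A)=0$.*

*(b) For $\Phi\in\mathscr S$, $\operatorname{Av}\int\nabla^2\psi_\Phi(w_A,w_A)=\operatorname{Av}\int\sigma_A^2\sigma_\Phi'$.*

*Proof.* By density assume $A\in\mathscr S$, and drop the subscript $A$. We have $\operatorname{div}(w\otimes w)=(\sigma w)'+\frac12\nabla(|w|^2-\sigma^2)$. So, if $X(\tau)$ is a trigonometric polynomial in $\tau$,

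$$\operatorname{Av}\int\nabla X(w,w)=\operatorname{Av}\int\big(X'\cdot\sigma w+\tfrac12(|w|^2-\sigma^2)\operatorname{div}X\big).$$

This proves (a).

For (b), take $X=w_\Phi$. We have $\sigma^2-|w|^2=\frac12(\partial_\tau^2-\Delta)\psi^2$, and $\sigma_\Phi'$ solves the wave equation. Thus $\operatorname{Av}\int(|w|^2-\sigma^2)\sigma_\Phi'=0$. The remaining term is

$$\operatorname{Av}\int\nabla\sigma_\Phi\cdot\sigma w=-\tfrac12\operatorname{Av}\int\sigma_\Phi(|w|^2+\sigma^2)'=\tfrac12\operatorname{Av}\int\sigma_\Phi'(|w|^2+\sigma^2)=\operatorname{Av}\int\sigma_\Phi'\sigma^2 .\qquad∎$$

**Lemma 9.** *For a suitable $\kappa_M>0$, the following holds. If $B_0\in H_0^2$ and $T<T_*(B_0)$, then (6) has an $H^2$ solution on $[0,T]$ with $B(0)=B_0$, for every continuous driving path. It satisfies $\|B(t)\|_{H^2}\le\|B_0\|_{H^2}/(1-T/T_*(B_0))$.*

*Proof.* Consider the Galerkin approximations on $\{\Omega\le N\}$. It suffices to prove the bound for them. Their coefficients are then equi-Lipschitz, so a subsequence converges in $C([0,T];L^2_0)$ to a solution.

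The form $\mathcal L_q$ is skew and does not couple distinct eigenspaces. Hence it vanishes on $(B,\Omega^4B)$ and on $(B,\Omega^4B^{\mathcal C})$. Since $\sigma_{\Omega^4B}=\partial_\tau^4\sigma_B$, integration by parts in $\tau$ gives

$$\mathcal N(B,B;\Omega^4B)=3\operatorname{Av}\int(\sigma_B^2)'''\sigma_B''=15\operatorname{Av}\int\sigma_B'(\sigma_B'')^2. \tag{20}$$

By (18), $\frac d{dt}\|B\|^2_{H^2}\le C\|B\|_{H^2}^3$. This settles the third case of (7). If $M$ is non-resonant, then $\mathcal N=0$ and $\|B\|_{H^2}$ is constant.

On a flat torus, $\sigma_B=\operatorname{Re}\sum_m\hat B(m)e^{i(m\cdot x+|m|\tau)}$, with $m$ in the dual lattice. Three modes contribute to $\mathcal N$ only if, in some order, $m_1+m_2=m_3$ and $|m_1|+|m_2|=|m_3|$. They are then positive multiples of one primitive vector $\theta$. Let $B_\theta$ be the part of $B$ on these multiples. By Cauchy–Schwarz,

$$\|\sigma_{B_\theta}'\|_\infty\le\sum_{l\ge1}|l\theta||\hat B(l\theta)|\le C|\theta|^{-1}\|B_\theta\|_{H^2}.$$

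Applying (20) to each $B_\theta$ gives

$$\frac d{dt}\|B^{\mathcal C}\|_{H^2}^2\le C\sum_{|\theta|\in\mathcal C}|\theta|^{-1}\|B_\theta\|_{H^2}^3\le C\lambda_{\mathcal C}^{-1}\|B^{\mathcal C}\|_{H^2}^3 .$$

So $\|B^{\mathcal C}(t)\|_{H^2}\le\|B_0^{\mathcal C}\|_{H^2}/(1-t/T_*)$ for every class. Summing the squares completes the proof. ∎

**Lemma 10.** *Let $B$ be an $H^2$ solution of (6) driven by a path $p$. Let $A(t)$ be bounded in $L^2_0$, with each $\langle A,\Phi\rangle$, $\Phi\in\mathscr S$, Lipschitz in $t$. Suppose that, for a bounded measurable $D\ge0$ and almost every $t$,*

$$\Big|\frac d{dt}\langle A,\Phi\rangle-\mathcal L_{p}(A,\Phi)-\mathcal N(A,A;\Phi)\Big|\le C\|\Phi\|_{H^2}D\qquad\text{for all }\Phi\in\mathscr S. \tag{21}$$

*Then*

$$\big|\langle A,B\rangle(t_1)-\langle A,B\rangle(t_0)\big|\le C\int_{t_0}^{t_1}\|B\|_{H^2}\big(\|A-B\|^2+D\big)\,dt .$$

*In particular, $H^2$ solutions conserve $\|B\|$ and are determined by their initial values.*

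*Proof.* Differentiate $\langle A,B^N\rangle$, which is a finite sum of products of Lipschitz functions. The linear terms are $\mathcal L_p(A^N,B^N)+\mathcal L_p(B^N,A^N)=0$. By (19), the quadratic terms are

$$\mathcal N(A,A;B^N)-2\mathcal N(A^N,B;B).$$

By (18) and (19), they converge boundedly to $\mathcal N(A-B,A-B;B)$ as $N\to\infty$. Integrate in time and use (18).

Taking $A=B$ and $D=0$ gives conservation. Taking for $A$ a second solution gives uniqueness by Gronwall's inequality. ∎

## 5. The limit equations with a defect

Equation (1) is globally well posed in $H^1(M)$, with persistence of regularity and conservation of mass and energy [BGT]. Direct computation gives

$$\partial_t\sigma=c\operatorname{div}j,\qquad\partial_tj=c\nabla\sigma+2\operatorname{div}\Theta+2\nabla e-c^{-1}\nabla\Delta\sigma. \tag{22}$$

Consequently, for a smooth function $\eta$,

$$\frac d{dt}\int\eta\,Ju=\int\Theta:S\nabla^\perp\eta. \tag{23}$$

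These identities extend from smooth solutions to $H^1$ solutions by approximation.

Let $q=(a,h_q)$ solve (5) on $[0,T]$, and let $u_0^\varepsilon$ have profile $(q(0),\mu,A_0)$ with any defect $D_0$. Apply Lemma 6 with $\mathcal K=a([0,T])$. Let $T_\varepsilon\le T$ be the largest time such that $\|Ju^\varepsilon(t)-J_{a(t)}\|_*\le\delta_0$ on $[0,T_\varepsilon]$. If $T_\varepsilon<T$, then equality holds at $T_\varepsilon$, by continuity.

**Proposition 11.** *Along a subsequence, $T_\varepsilon\to\bar T>0$, and there is a Lipschitz path $b$ on $[0,T]$ with*

$$\sup_{t\le T_\varepsilon}\|Ju^\varepsilon(t)-J_{b(t)}\|_*\to0. \tag{24}$$

*On $[0,\bar T)$ there are a Lipschitz path of states $p=(b,h)$ and a bounded path $A(t)\in L_0^2$ with Lipschitz coefficients such that:*

1. *$p(0)=q(0)$, $A(0)=A_0$, and $D(t):=\mathcal E-W(p(t))-\frac12\mu^2|M|-\frac12\|A(t)\|^2\ge0$.*
2. *For almost every $t$, $|\dot p-\mathcal V(p)|\le CD$ and (21) holds. Here $C$ depends only on $M$ and $q$.*
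3. *If $D(t)=0$ and $A(t)\in H_0^2$, then (8) holds with $p,A$ in place of $q,B$.*

*Proof.* **Step 1: Lipschitz vortex centres.** Let $\xi(t)$, $t\le T_\varepsilon$, be given by Lemma 6. Let $m$ be the supremum of $\operatorname{dist}(\xi(t_0),\xi(t_1))$ over $|t_1-t_0|\le\varepsilon^{3/4}$.

For two such times use (23) with

$$\eta=\chi(|y|/r_1)\,\mathbf e\cdot y,\qquad y=\exp^{-1}_{\xi_k(t_0)}x,$$

where the unit vector $\mathbf e$ points towards $\xi_k(t_1)$. The Hessian of $\eta$ vanishes at $\xi_k(t_0)$. By (11), the right side of (23) is therefore at most $C(1+mL)$ in absolute value between the two times. It follows that $m\le C\varepsilon^{3/4}(1+mL)$, and so $m\le C\varepsilon^{3/4}$.

Interpolate $\xi$ geodesically between consecutive multiples of $\varepsilon^{3/4}$, and extend it by a constant after the last one. We obtain uniformly Lipschitz paths $b^\varepsilon$ on $[0,T]$, within $C\varepsilon^{3/4}$ of $\xi$ on $[0,T_\varepsilon]$. Thus (10)–(12) hold for $(u^\varepsilon(t),b^\varepsilon(t))$.

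Along a subsequence, $b^\varepsilon\to b$ uniformly and $T_\varepsilon\to\bar T$. This gives (24). Since $b(0)=a(0)$, the definition of $T_\varepsilon$ forces $\bar T>0$.

**Step 2: the corrected momentum identity.** We use two kinds of test pairs $(\varsigma,X)(\tau)$:

- *acoustic pairs* $(\sigma_\Phi,w_\Phi)$, with $\Phi\in\mathscr S$;
- *static pairs* $(0,X)$, with $X$ smooth, divergence-free and independent of $\tau$.

Both satisfy $\varsigma'=\operatorname{div}X$ and $X'=\nabla\varsigma$. Put

$$I^\varepsilon(t)=\int\big(\sigma^\varepsilon(t)\,\varsigma(ct)+j^\varepsilon(t)\cdot X(ct)\big).$$

When we differentiate using (22), the terms of order $c$ cancel:

$$\dot I^\varepsilon=-2\int\big(\Theta:SX(ct)+e\operatorname{div}X(ct)\big)+O(\varepsilon). \tag{25}$$

For $0<r\le r_1$ and $y_k=\exp_{b_k}^{-1}x$, define the corrector and the corrected field

$$\eta_r[b,X]=\tfrac12\sum_k\chi(|y_k|/r)\;y_k^\perp\cdot SX(b_k)y_k,\qquad X_r[b]=X-\nabla^\perp\eta_r[b,X].$$

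A trace-free symmetric matrix $S$ satisfies $\nabla^\perp(\frac12y^\perp\cdot Sy)=Sy$. Hence

$$SX_r(b_k)=0,\quad X_r(b_k)=X(b_k),\quad\operatorname{div}X_r=\operatorname{div}X,\quad\|\nabla X_r\|_\infty\le C\|\nabla X\|_\infty, \tag{26}$$

with $C$ independent of $r$. Also $X_r=X$ outside $\{\varrho_b<r\}$, and $|\nabla\eta_r|\le C\|\nabla X\|_\infty\varrho_b$.

Let $\eta^\varepsilon(t)=\eta_r[b^\varepsilon(t),X(ct)]$ and $X^\varepsilon(t)=X(ct)-\nabla^\perp\eta^\varepsilon(t)$. By (23) and (25),

$$\frac d{dt}\Big(I^\varepsilon+2\int\eta^\varepsilon Ju^\varepsilon\Big)=-2\int\big(\Theta:SX^\varepsilon+e\operatorname{div}X^\varepsilon\big)+2\int\partial_t\eta^\varepsilon\,Ju^\varepsilon+O(\varepsilon).$$

By (12), $\int\eta^\varepsilon Ju^\varepsilon=O(\varepsilon)$. Next,

$$\partial_t\eta^\varepsilon=c\,\eta_r[b^\varepsilon,X'(ct)]+\dot b^\varepsilon\cdot\partial_b\eta_r .$$

By (12), the first term contributes at most $C_X(r^{1/2}+\varepsilon^{1/3})$, with $C_X$ independent of $r$ and $\varepsilon$. For fixed $r$, the second term is bounded in $C^1$ and vanishes at each $b_k^\varepsilon$. By (10) it contributes $O(\varepsilon^{2/3})$.

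The logarithmic term in $\mathcal G_\varepsilon$ averages out. Indeed,

$$\operatorname{div}X(ct,b_k^\varepsilon)=c^{-1}\Big(\frac d{dt}\big[\varsigma(ct,b_k^\varepsilon)\big]-\dot b_k^\varepsilon\cdot\nabla\varsigma(ct,b_k^\varepsilon)\Big),$$

so the time integral of that term is $O(\varepsilon L)$.

Write $\mathcal G^\varepsilon(t)=\mathcal G_\varepsilon(u^\varepsilon(t),b^\varepsilon(t),X^\varepsilon(t))$. For fixed $r$ and $X$ we have proved, uniformly in $t_0,t_1\le T_\varepsilon$,

$$\Big|I^\varepsilon(t_1)-I^\varepsilon(t_0)+2\int_{t_0}^{t_1}\mathcal G^\varepsilon\,dt\Big|\le C_Xr^{1/2}|t_1-t_0|+o(1). \tag{27}$$

**Step 3: compactness.** By (10), $I^\varepsilon$ is bounded. By (14) and (27) with $r=r_1$, it is equi-Lipschitz up to a uniform $o(1)$. Extract diagonally over bases of $\mathscr S$ and $\mathcal H$. Then $I^\varepsilon(t)$ converges for every $t<\bar T$, with a Lipschitz limit $I(t)$, for all acoustic pairs and all static pairs with $X\in\mathcal H$. For the latter pairs, $I(t)=\int h(t)\cdot X$ defines $h(t)\in\mathcal H$. Put $p=(b,h)$.

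Fix $t<\bar T$. Any subsequence has a further subsequence along which Lemma 7 applies to $u^\varepsilon(t)$ and $e^{ict\lambda}$ converges for every eigenvalue $\lambda$ of $\Omega$. Then $e^{ict\Omega}$ converges strongly to a unitary operator $U$. The state given by Lemma 7 is $p(t)$. By conservation of mass, the limit $s$ has mean $\mu$.

Put $Z=s-\mu+i\Omega\psi\in L_0^2$. For acoustic pairs, $I(t)=\langle Z,U\Phi\rangle$. Thus $A(t):=U^*Z$ does not depend on the further subsequence, and

$$I(t)=\langle A(t),\Phi\rangle,\qquad\big(\mu+\sigma_{A(t)}(ct),\,w_{A(t)}(ct)\big)\to(s,w)\quad\text{in }L^2. \tag{28}$$

For every static pair, $I^\varepsilon(t)\to I(t):=\int v_{p(t)}\cdot X$.

The number $D$ in Lemma 7 equals $D(t)$. This proves assertion 1. By (4), it also bounds $h$, $\|A\|$ and $D$. If $A(t)\in H_0^2$, the convergence in (28) holds in $H^2\subset L^\infty$. Assertion 3 then follows from the last statement of Lemma 7 and $\nabla u_*=iu_*(v+w)$.

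**Step 4: averaging.** Define the bounded Borel function

$$\Gamma_r(t,\tau)=\mathcal F_{p(t)}\big(X(\tau)_r[b(t)];\ \mu+\sigma_{A(t)}(\tau),\ w_{A(t)}(\tau)\big).$$

Along the further subsequences of Step 3, $X^\varepsilon(t)$ and $X(ct)_r[b(t)]$ converge in $C^2$ to the same limit. So (15), (26) and (28) give, for every $t<\bar T$,

$$\limsup_{\varepsilon\to0}\Big(|\mathcal G^\varepsilon(t)-\Gamma_r(t,ct)|-C\|\nabla X(ct)\|_\infty D(t)\Big)\le0. \tag{29}$$

The expression in parentheses is bounded, so the reverse Fatou lemma allows us to integrate (29) in time.

If $A$ is replaced by $A^N$, then $\Gamma_r$ becomes a trigonometric polynomial in $\tau$ with fixed frequencies and bounded measurable coefficients. The error is $O(\|A(t)-A^N(t)\|)$ uniformly in $\tau$, and this tends to zero in $L^1(dt)$. Similarly, $\|\nabla X(\tau)\|_\infty$ is a uniform limit of trigonometric polynomials. The Riemann–Lebesgue lemma and (27) therefore give

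$$\Big|I(t_1)-I(t_0)+2\int_{t_0}^{t_1}\operatorname{Av}\Gamma_r\,dt\Big|\le C\operatorname{Av}\|\nabla X\|_\infty\int_{t_0}^{t_1}D\,dt+C_Xr^{1/2}|t_1-t_0|. \tag{30}$$

**Step 5: static pairs.** The term $\mathcal F^1$ has mean zero, since it is linear in $\psi_A$. The term $\mathcal F^2$ has mean zero by Lemma 8(a). By Lemma 5(c) and (26), $\mathcal F^0=2\pi\sum_kd_kV_k(p)\cdot X^\perp(b_k)$. Letting $r\to0$ in (30), we get, for almost every $t$,

$$\Big|\frac d{dt}\int v_p\cdot X+4\pi\sum_kd_kV_k(p)\cdot X^\perp(b_k)\Big|\le C\|\nabla X\|_\infty D .$$

For $X\in\mathcal H$, this is the second equation of (5) with error $O(D)$. For $X=\nabla^\perp\eta$ we have $\int v_p\cdot X=-2\pi\sum_kd_k\eta(b_k)$, and hence

$$\Big|\sum_kd_k\nabla\eta(b_k)\cdot\big(\dot b_k+2V_k(p)\big)\Big|\le C\|\eta\|_{C^2}D .$$

Using a countable dense set of $\eta$, we may take the exceptional set of times independent of $\eta$. Localizing $\eta$ near each $b_k(t)$ gives $|\dot p-\mathcal V(p)|\le CD$.

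**Step 6: acoustic pairs.** Let $X=w_\Phi$ with $\Phi=\Phi^N$. Then $f=\operatorname{div}X=\sigma_\Phi'$. The term $\mathcal F^0$ is linear in $X(\tau)$, so its mean is zero.

In $\operatorname{Av}\mathcal F^1$ only frequencies present in $\Phi$ contribute. We may thus replace $A$ by the smooth function $A^N$ and integrate by parts. By (26) and $v_p\in L^1$, as $r\to0$,

$$\operatorname{Av}\mathcal F^1=\operatorname{Av}\int\big(2SX_r(v_p,w_{A^N})+f\,v_p\cdot w_{A^N}\big)\longrightarrow2\operatorname{Av}\int\nabla^2\psi_\Phi(v_p,w_{A^N}).$$

The orbit $\{w_A(\tau)\}$ is precompact in $L^2$. So (26) and Lemma 8(b) give

$$\operatorname{Av}\mathcal F^2\longrightarrow\operatorname{Av}\int\big(\sigma_A^2+\tfrac12(\mu+\sigma_A)^2\big)\sigma_\Phi' .$$

Thus $-2\operatorname{Av}\Gamma_r\to\mathcal L_p(A,\Phi)+\mathcal N(A,A;\Phi)$, boundedly in $t$. Now (30) and (18) give (21). The exceptional set of times is made independent of $\Phi$ by taking a countable dense subset of each space $\{\Omega\le N\}$. ∎

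## 6. Proofs of Theorems 3 and 4

It suffices to prove the conclusions along a further subsequence of any given subsequence. We use the one provided by Proposition 11.

Let $\tilde B$ be an $H^2$ solution of (6), driven by the limit path $p$, on an interval $[t_0,t_1]\subset[0,\bar T)$. Define the relative energy

$$\mathcal R=D+\tfrac12\|A-\tilde B\|^2=\mathcal E-\tfrac12\mu^2|M|+\tfrac12\|\tilde B\|^2-W(p)-\langle A,\tilde B\rangle .$$

The path $p$ stays in a compact set of states determined by $q$ and an upper bound for $\mathcal E$. By Lemma 5(d) and Proposition 11, $|\frac d{dt}W(p)|\le CD$. Lemma 10 shows that $\|\tilde B\|$ is constant and controls $\langle A,\tilde B\rangle$. Hence

$$\mathcal R(t)\le\mathcal R(t_0)+C\int_{t_0}^t\big(1+\|\tilde B\|_{H^2}\big)\mathcal R\,dt'. \tag{31}$$

**Proof of Theorem 4.** We may assume $\mathcal R_0\le1$, which bounds $\mathcal E$ in terms of $q,\mu,B_0$. Take $\tilde B(0)=B_0$. Lemma 9 bounds $\tilde B$ on $[0,\bar T)$ independently of $p$. So (31) gives $D\le\mathcal R\le C\mathcal R_0$.

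It follows that $|\dot p-\mathcal V(p)|\le C\mathcal R_0$. Gronwall's inequality gives $\operatorname{dist}(p,q)\le C\mathcal R_0$ on $[0,\bar T)$. By (24),

$$\sup_{t\le T_\varepsilon}\|Ju^\varepsilon(t)-J_{a(t)}\|_*\le C\mathcal R_0+o(1).$$

If $C\mathcal R_0<\delta_0$, this forces $T_\varepsilon=T$ for small $\varepsilon$. ∎

**Proof of Theorem 3.** Let $t_0$ be the supremum of the times $t<\bar T$ such that $(p,A)=(q,B)$ on $[0,t]$. Suppose $t_0<\bar T$. By continuity of $p$ and of the coefficients of $A$, equality holds at $t_0$. Since $W(q)$ and $\|B\|$ are conserved, $D(t_0)=D_0=0$.

By Lemma 9 there is a solution $\tilde B$ driven by $p$, with $\tilde B(t_0)=B(t_0)$, on a short interval $[t_0,t_1]$. By (31), $\mathcal R=0$ there. Thus $D=0$ and $A=\tilde B$. So $p$ solves (5), whence $p=q$. By uniqueness in Lemma 10, $\tilde B=B$. This contradicts the definition of $t_0$.

Therefore $(p,A,D)=(q,B,0)$ on $[0,\bar T)$. As above, (24) forces $T_\varepsilon=T$ and gives the vortex law. Assertion 3 of Proposition 11 gives (8). ∎

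## 7. Proofs of Theorems 1 and 2

**The profile of the data (3).** Tildes refer to $\tilde u_0^\varepsilon$. We have $|\tilde u|^2\to1$ and $\tilde\sigma\rightharpoonup0$ in $L^2$. The current $\tilde j$ is bounded in $L^1$ and converges to $v_{q_0}$ as a distribution. Also $s\in L^\infty\cap W^{1,4}$, and $\nabla\psi$ is continuous. Now

$$\sigma=\tilde\sigma+|\tilde u|^2s,\qquad j=(1+\sqrt2\varepsilon s)(\tilde j+|\tilde u|^2\nabla\psi).$$

So $\sigma\rightharpoonup s$, $\|\sigma\|^2=\|\tilde\sigma\|^2+\|s\|^2+o(1)$, and $j-\tilde j-\nabla\psi\to0$ in $L^1$. In particular $\|Ju_0^\varepsilon-J_{a^0}\|_*\to0$.

The amplitude factor in (3) changes the Dirichlet energy by $O(\varepsilon L)$. The phase factor changes it by

$$\int\big(\tilde j\cdot\nabla\psi+\tfrac12|\tilde u|^2|\nabla\psi|^2\big)\to\tfrac12\|\nabla\psi\|^2,$$

because $\operatorname{div}v_{q_0}=0$. Hence (3) has defect zero and profile $(q_0,\mu,A_0)$, where $\mu$ is the mean of $s$ and $A_0=s-\mu+i\Omega\psi$.

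Set $T_*(s,\psi)=T_*(A_0)$. By Theorem 3 and Lemma 9, the vortex law holds for $T<\min(T_{\rm col},T_*)$.

**Proof of Theorem 1.** The lower bound for $T_*$ follows from (7) and $\lambda_{\mathcal C}\ge2\pi$. The function $1/T_*$ is a continuous norm on $H_0^2$, which gives openness.

For each prime $\mathfrak p\equiv1\pmod4$ choose $m_{\mathfrak p}\in\mathbb Z^2$ with $|m_{\mathfrak p}|^2=\mathfrak p$. The eigenvalues $2\pi\sqrt{\mathfrak p}$ lie in distinct classes, and each is the least element of its class. Take

$$A_0=\alpha\sum_{\mathfrak p\le P}\mathfrak p^{-1/2}e^{2\pi i\,m_{\mathfrak p}\cdot x}.$$

Then $T_*(A_0)=\kappa_M/(2\pi\alpha)$, independently of $P$. The excess energy is $\frac12\alpha^2\sum_{\mathfrak p\le P}1/\mathfrak p$, which diverges as $P\to\infty$ by Dirichlet's theorem. Choose $\alpha$ small, and then $P$ large. ∎

**Proof of Theorem 2.** We show that the surfaces in question are non-resonant.

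On the unit sphere the eigenvalues of $\Omega$ are $\lambda_l=\sqrt{l(l+1)}$. Squaring shows that $\lambda_l+\lambda_m>\lambda_{l+m}$ for $l,m\ge1$. So $\lambda_l+\lambda_m=\lambda_k$ implies $k>l+m$. A spherical harmonic of degree $k$ is then orthogonal to any product of harmonics of degrees $l$ and $m$.

For a general surface, list the positive eigenvalues of $\Omega$ with multiplicity. For fixed $l,m,k$, the condition $\lambda_l+\lambda_m\ne\lambda_k$ is open in the space of smooth metrics. By Baire's theorem it suffices to show that it is dense.

Suppose equality holds on an open set of metrics. Metrics with simple spectrum are dense [U, BU], so this set contains one, say $g$, with real normalized eigenfunctions $\phi_i$. Under the variation $e^{2tf}g$, we have $\dot\lambda_i=-\lambda_i\int f\phi_i^2$ at $t=0$. Since $f$ is arbitrary,

$$\lambda_l\phi_l^2+\lambda_m\phi_m^2=\lambda_k\phi_k^2\quad\text{on }M .$$

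Let $O$ be a nodal domain of $\phi_k$. Its first Dirichlet eigenvalue is $\lambda_k^2$. But $\phi_l$ and $\phi_m$ vanish on $\partial O$, and at least one of them is not identically zero in $O$. So that eigenvalue is at most $\max(\lambda_l,\lambda_m)^2<\lambda_k^2$, a contradiction. ∎

The regularity of the sound can be dropped generically.

**Corollary 12.** *Let $M$ be non-resonant, let $q$ solve (5) on $[0,T]$, and fix $\mu$. There is a dense $G_\delta$ set of $A_0\in L^2_0$, containing $H^2_0$, such that the vortex law holds on $[0,T]$ for all data with profile $(q(0),\mu,A_0)$ and defect zero.*

*Proof.* Let $\vartheta(A_0)$ be the supremum, over all such data, of the left side in Theorem 4. Set it to zero if there are no such data. Since $T_*=\infty$, Theorem 4 shows that the interior of $\{\vartheta<1/m\}$ in $L^2_0$ contains $H_0^2$ for every $m\ge1$. Intersect these interiors. ∎

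## References

- [BU] S. Bando, H. Urakawa, *Generic properties of the eigenvalue of the Laplacian for compact Riemannian manifolds*, Tôhoku Math. J. 35 (1983).
- [BJS] F. Bethuel, R. Jerrard, D. Smets, *On the NLS dynamics for infinite energy vortex configurations on the plane*, Rev. Mat. Iberoam. 24 (2008).
- [BGT] N. Burq, P. Gérard, N. Tzvetkov, *Strichartz inequalities and the nonlinear Schrödinger equation on compact manifolds*, Amer. J. Math. 126 (2004).
- [CS] K.-S. Chen, P. Sternberg, *Dynamics of Ginzburg–Landau and Gross–Pitaevskii vortices on manifolds*, arXiv:1211.6780.
- [CJ] J. Colliander, R. Jerrard, *Vortex dynamics for the Ginzburg–Landau–Schrödinger equation*, IMRN (1998); *Ginzburg–Landau vortices: weak stability and Schrödinger equation dynamics*, J. Anal. Math. 77 (1999).
- [dPJM] M. del Pino, R. Juneman, M. Musso, *Vortex dynamics for the Gross–Pitaevskii equation*, arXiv:2507.18590.
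- [DM] D. Donatelli, P. Marcati, *Low Mach number limit for the quantum hydrodynamics system*, arXiv:1605.01276.
- [Gu] B. Gustafsson, *Vortex pairs and dipoles on closed surfaces*, J. Nonlinear Sci. 32 (2022).
- [JSm] R. Jerrard, D. Smets, *Vortex dynamics for the two dimensional non homogeneous Gross–Pitaevskii equation*, arXiv:1301.5213.
- [JS1] R. Jerrard, D. Spirn, *Refined Jacobian estimates for Ginzburg–Landau functionals*, Indiana Univ. Math. J. 56 (2007).
- [JS2] R. Jerrard, D. Spirn, *Refined Jacobian estimates and Gross–Pitaevsky vortex dynamics*, Arch. Ration. Mech. Anal. 190 (2008).
- [JS3] R. Jerrard, D. Spirn, *Hydrodynamic limit of the Gross–Pitaevskii equation*, arXiv:1310.4558.
- [KMMS] M. Kurzke, C. Melcher, R. Moser, D. Spirn, *Vortex dynamics in the presence of excess energy for the Landau–Lifshitz–Gilbert equation*, arXiv:1203.4426.
- [LW] C.-K. Lin, K.-C. Wu, *Anelastic approximation of the Gross–Pitaevskii equation for general initial data*, arXiv:1512.00310.
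- [LX] F.-H. Lin, J. Xin, *On the incompressible fluid limit and the vortex motion law of the nonlinear Schrödinger equation*, Comm. Math. Phys. 200 (1999).
- [Ma] N. Masmoudi, *Incompressible, inviscid limit of the compressible Navier–Stokes system*, Ann. Inst. H. Poincaré Anal. Non Linéaire 18 (2001).
- [MSS] G. Mockenhaupt, A. Seeger, C. Sogge, *Local smoothing of Fourier integral operators and Carleson–Sjölin estimates*, J. Amer. Math. Soc. 6 (1993).
- [Sc] S. Schochet, *Fast singular limits of hyperbolic PDEs*, J. Differential Equations 114 (1994).
- [Se] S. Serfaty, *Mean field limits of the Gross–Pitaevskii and parabolic Ginzburg–Landau equations*, arXiv:1507.03821.
- [U] K. Uhlenbeck, *Generic properties of eigenfunctions*, Amer. J. Math. 98 (1976).
- [ZBJ] Y. Zhu, W. Bao, H. Jian, *Quantized vortex dynamics of the nonlinear Schrödinger equation on torus with non-vanishing momentum*, arXiv:2304.02987.
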